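# Differentiable solutions of semialgebraic equations. A nonlinear Whitney problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bierstone and Milman asked whether a semialgebraic function that extends to a $\mathcal C^m$ function has a semialgebraic $\mathcal C^m$ extension. The same question has been asked for solutions of linear equations. For general $m$, positive answers are known in the plane, on curves, and with a loss of differentiability. We show that the phenomenon does not depend on linearity. On a bounded semialgebraic set of any dimension, a system of polynomial equations and weak inequalities with semialgebraic coefficients that has a $\mathcal C^m$ solution, $m\ge1$, has a semialgebraic $\mathcal C^m$ solution. There is no loss of differentiability and no convexity hypothesis.

## 1. Introduction

Whitney [W] asked how to decide, from the values of a function on a closed set $X\subset\mathbb R^n$, whether it has a $\mathcal C^m$ extension. Bierstone, Milman and Pawłucki [BMP], building on Glaeser's solution for $m=1$, introduced paratangent bundles of higher order. They obtained a criterion for compact subanalytic sets, with a loss of differentiability. Fefferman [F] then solved Whitney's problem by a related iteration.

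These theorems do not produce a tame extension from tame data. Bierstone and Milman asked (see [Z]) whether the extension can be taken semialgebraic when the function is semialgebraic. Fefferman and Kollár [FK] raised the corresponding question for linear systems $A(x)f(x)=g(x)$. The extension problem was solved for $m=1$ by Aschenbrenner and Thamrongthanyalak [AT]. Both problems were solved for $n=2$ by Fefferman and Luli [FL], for $\dim X=1$ by Bierstone and Campesato [BC], and with a loss of differentiability by Bierstone, Campesato and Milman [BCM]. There are also results for Lipschitz solutions of linear equations [PR] and for linear inequalities in one variable [JL].

For nonlinear systems, there are results at the two ends of the scale. Analytic solutions of Nash equations on a compact Nash manifold can be approximated by Nash solutions [CRS]. Continuous solutions can be replaced by semialgebraic ones when there is one variable or one unknown [ST].

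Our main result treats nonlinear systems in every dimension and every finite order $m\ge 1$.

**Theorem 1.1.** *Let $X\subset\mathbb R^n$ be a bounded semialgebraic set, and let $Y\subset X\times\mathbb R^k$ be a semialgebraic set with closed fibres $Y_x$. Let $m\ge1$. Suppose there is $f\in\mathcal C^m(\mathbb R^n,\mathbb R^k)$ such that*
$$f(x)\in Y_x\quad\text{for all }x\in X.$$
*Then there is a semialgebraic $F\in\mathcal C^m(\mathbb R^n,\mathbb R^k)$ with the same property. It can be chosen arbitrarily close to $f$, uniformly on $X$.*

For $s=l+\alpha$, where $l\in\mathbb N$ and $0<\alpha\le1$, write $\mathrm{Lip}^s=\mathcal C^{l,\alpha}$.

**Theorem 1.2.** *Theorem 1.1 holds with $\mathrm{Lip}^s$ in place of $\mathcal C^m$, for every rational $s\ge1$.*

Taking affine or polyhedral fibres, we answer the two questions above on bounded sets.

**Corollary 1.3.** *Let $X$ be bounded and semialgebraic, and let $m\ge1$. A semialgebraic function on $X$ with a $\mathcal C^m$ extension has a semialgebraic $\mathcal C^m$ extension. A semialgebraic system of linear equations and weak inequalities on $X$ with a $\mathcal C^m$ solution has a semialgebraic $\mathcal C^m$ solution.*

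**Corollary 1.4.** *Let $X$ and $m$ be as above. Let $\varphi:\mathbb R^k\to\mathbb R^l$ be continuous and semialgebraic, and let $g:X\to\mathbb R^l$ be semialgebraic. If $g=\varphi\circ f$ on $X$ for some $f\in\mathcal C^m(\mathbb R^n,\mathbb R^k)$, then $f$ can be chosen semialgebraic.*

For example, a semialgebraic function on $X$ that is a sum of $k$ squares of $\mathcal C^m$ functions is a sum of $k$ squares of semialgebraic $\mathcal C^m$ functions.

We will construct solutions with error $O(\eta)$, whose complexity and norm remain bounded as $\eta\to0$. Local solutions of a nonlinear problem cannot be averaged, so we work with continuous families of local solutions, nested to a finite depth. These are recorded as strategies in a game, and a semialgebraic strategy can be converted into a function (Section 3).

The Taylor polynomials of $f$ give strategies on balls of radius $\eta$. Section 4 gives two ways to enlarge the balls. One crosses a bounded number of singular points, and the other thickens a solution given on a generic slice. Section 5 shows that these operations suffice outside a set with fewer types of "paratangent planes". The process therefore ends after a number of steps independent of $\eta$. In Section 6, we deform the resulting strategies into a semialgebraic family.

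The induction on stopping scales is modelled on Fefferman's method [F], and its termination is in the spirit of Glaeser's lemma [BMP, Lemma 3.3]. The motions of Section 2 are an elementary uniform version of the trivializations of Parusiński and Păunescu [PP], which come from Whitney's interpolation and Zariski's equisingularity. That one can work on transverse slices at generic points is an idea of [FL].

**Conventions.** Norms are Euclidean, and $B(a,r)$ is a closed ball. Most objects depend on a small parameter $\eta>0$, often omitted from the notation. Constants $c,C,K$ and all bounds are independent of $\eta$, and we shrink the range of $\eta$ freely. "Semialgebraic" includes the dependence on $\eta$; "continuous" refers to fixed $\eta$.

We use the standard facts of semialgebraic geometry [vdD]. In particular, a positive semialgebraic function of $\eta$ is bounded below by a power of $\eta$. Also, if a first-order condition can be satisfied, for each value of some parameters, by an object of bounded complexity, then it can be satisfied by a semialgebraic family.

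## 2. Steady motions

**Definition 2.1.** A *motion of radius $\rho$* in $\mathbb R^d$ is a holomorphic map $x(w)$ from a complex ball $|w|<\rho$ to $\mathbb C^d$ that is real at real points. A holomorphic function $g$ on this ball is *steady* if $|g(w)-g(0)|\le|g(0)|/2$. A set of polynomials is *steady along* $x$ if $h\circ x$ is steady for each member $h$.

A steady function vanishes identically or nowhere. By the Schwarz lemma, it satisfies
$$|g(w)-g(0)|\le C|g(0)|\,|w|/\rho. \tag{2.1}$$
Conversely, (2.1) implies steadiness on every ball of radius $c\rho$ centred within $c\rho$ of $0$.

Let $\mathcal H$ be a finite set of real polynomials in $(x,y)\in\mathbb R^d\times\mathbb R$, containing $y$. A *truncation* of a polynomial is obtained by deleting its terms above some degree in $y$. We define a finite set $\partial\mathcal H$ of polynomials in $x$. It contains the coefficients of the members of $\mathcal H$. For each product of two truncations of members (possibly equal), with leading coefficient $a$ and roots $\xi_i$, it also contains the coefficients of
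$$a^e\prod_{i,j,k,l}(Z-\xi_i-\xi_j+\xi_k+\xi_l). \tag{2.2}$$
Here $e$ depends on the degree and is large enough to clear denominators. Zero polynomials are discarded.

The *nodes* over $x\in\mathbb R^d$ are the real parts of the roots of the nonzero polynomials $h(x,\cdot)$, $h\in\mathcal H$, listed increasingly with multiplicities. Write $x\sim x'$ if the two lists have the same length and the same pattern of equalities. In this case, let $\phi_{x,x'}$ be the homeomorphism of $\mathbb R$ that matches the nodes, is affine between them, and is a translation on the two unbounded intervals. Then $\phi_{x',x''}\phi_{x,x'}=\phi_{x,x''}$. Where no leading coefficient vanishes, the nodes are continuous, and $\phi_{x,x'}(y)$ is jointly continuous on $\{x\sim x'\}\times\mathbb R$.

**Lemma 2.2.** *Suppose that $\partial\mathcal H$ is steady along a motion $x(w)$ of radius $\rho$. Then $x(w)\sim x(0)$ for real $|w|<c\rho$. For each $y\in\mathbb R$, the map*
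$$w\mapsto\big(x(w),\phi_{x(0),x(w)}(y)\big)$$
*extends to a motion of radius $c\rho$ along which $\mathcal H$ is steady. The constant $c$ depends only on the degrees.*

*Proof.* The degrees in $y$ are constant along the motion, as is the multiplicity of the root $Z=0$ in each relevant polynomial (2.2). By continuity of roots, a sum $\zeta=\xi_i+\xi_j-\xi_k-\xi_l$ that vanishes at a point therefore vanishes nearby. Taking $j=l$, we see that the roots have constant multiplicities, so they are holomorphic.

A nonzero sum $\zeta$ is a root of a polynomial with steady coefficients $c_i$. Thus $|\zeta(w)|$ is within a bounded factor of one of the finitely many numbers $|c_i(0)/c_j(0)|^{1/(j-i)}$. By connectedness, $|\zeta(w)|\le C|\zeta(0)|$, so $\zeta$ satisfies (2.1).

At real $w$, conjugation acts on the roots by a fixed permutation. Hence $\operatorname{Re}\xi_i$ and $\operatorname{Im}\xi_i$ extend holomorphically, and the imaginary parts and the differences of nodes satisfy (2.1). This gives $x(w)\sim x(0)$ on a smaller ball.

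Put $y(w)=\phi_{x(0),x(w)}(y)$. Then $y(w)-\operatorname{Re}\xi_i(w)$ is a linear combination, with constant coefficients of one sign, of $1$ and the gaps between nodes. So it satisfies (2.1). The same follows for $y(w)-\xi_i(w)$, and then for each $h\in\mathcal H$ by factorization. $\square$

**Lemma 2.3.** *Let $0<s\le m+1$. Let $F_\lambda(z)$ be a semialgebraic family of maps, supported in a fixed ball, with bounded $\mathrm{Lip}^s$ norms. There is a finite set of polynomials in $(\eta,\lambda)$ with the following property. If it is steady along a motion $\lambda(w)$ of radius $\rho$ starting in the parameter set, with $\eta$ fixed, then*
$$(w,z)\mapsto F_{\lambda(\rho w)}(z),\qquad w\text{ real},\ |w|\le c,$$
*has bounded $\mathrm{Lip}^s$ norm.*

*Proof.* We can assume $\rho=1$. Let $Z$ be the set of $(\lambda,z,J)$, where $z$ lies in a large fixed ball and $J$ is the list of derivatives of $F_\lambda$ at $z$ of orders $<s$. Take polynomials defining $Z$. Eliminate the coordinates of $(z,J)$ successively, each time adjoining the coordinate and applying $\partial$.

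By Lemma 2.2, each point of $Z$ over $\lambda(w_0)$, $|w_0|\le c$, lies on a motion $(\lambda(w),z(w),J(w))$ of fixed radius about $w_0$ whose real points lie in $Z$. The coordinates of $(z(w),J(w))$ are steady, so their derivatives are bounded on a smaller ball.

Let $Q(w,\cdot)$ be the Taylor polynomial of $F_{\lambda(w)}$ at $z(w)$. The derivatives of $Q$ of orders $\le m+1$ are bounded, and
$$|F_{\lambda(w)}(z)-Q(w,z)|\le C|z-z(w)|^s\le C\big(|z-z(w_0)|+|w-w_0|\big)^s .$$
So at every point our map has a polynomial approximation of degree $<s$, with bounded coefficients and error $C\,\mathrm{dist}^s$ on a ball of fixed radius. The converse of Taylor's theorem gives the result. $\square$

A homeomorphism of $\mathbb R^N$ is *cylindrical* if its $j$th component depends only on $p_1,\dots,p_j$ and increases with $p_j$. We obtain such homeomorphisms after an arbitrarily small linear change of coordinates.

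**Proposition 2.4.** *Let $\mathcal H$ be a finite set of polynomials in $(\eta,q,p)$, where $q\in\mathbb R^d$ and $p\in\mathbb R^N$. Let $R>0$ and $K\in\mathbb N$. There exist:*

- *a linear automorphism $S=\mathrm{id}+O(\eta^K)$ of $\mathbb R^{d+N}$, polynomial in $\eta$;*
- *a finite set $\mathcal H_0$ of nonzero polynomials in $(\eta,q)$;*
- *cylindrical homeomorphisms $\Phi_{q,q'}$ of $\mathbb R^N$, defined for $(q,q')$ in a semialgebraic equivalence relation, semialgebraic and jointly continuous, with $\Phi_{q',q''}\Phi_{q,q'}=\Phi_{q,q''}$.*

*They have the following property. If $\mathcal H_0$ is steady along a motion $q(w)$ of radius $\rho$, then, for every $p$, the map $(q(w),\Phi_{q(0),q(w)}(p))$ extends to a motion of radius $c\rho$. The polynomials $p_j$, $p_j\pm R$ and $h\circ S$, $h\in\mathcal H$, are steady along it.*

*Proof.* Start with $\mathcal H_N=\mathcal H$, and descend on $j$. At stage $j$, make the substitution
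$$x\mapsto x+\eta^Kp_j\,v,\qquad x=(q,p_1,\dots,p_{j-1}),$$
in $\mathcal H_j,\dots,\mathcal H_N$. For a generic constant vector $v$, the leading coefficient in $p_j$ of each member of $\mathcal H_j$ becomes a nonzero polynomial in $\eta$ alone. Adjoin $p_j$ and $p_j\pm R$ to $\mathcal H_j$, and set $\mathcal H_{j-1}=\partial\mathcal H_j$.

The later substitutions commute with this application of $\partial$. They affect neither the leading coefficients nor the polynomials just adjoined. Let $S$ be the composite of the substitutions. Define $p'=\Phi_{q,q'}(p)$ by
$$p'_j=\phi_{(q,p_{<j}),(q',p'_{<j})}(p_j),$$
whenever these maps are defined for all $p$. The assertions follow by applying Lemma 2.2 $N$ times. $\square$

The next variant preserves any number of thresholds. Call $\tau=(\tau_0,\dots,\tau_L)$ *$K'$-rapid* if $0<\tau_0\le1/K'$ and $0<\tau_{j+1}\le\tau_j^{K'}$ for all $j<L$.

**Proposition 2.5.** *Let $W_\eta\subset\Pi=[-R,R]^N$ be a semialgebraic family, and let $K\in\mathbb N$. There is $K'$, independent of $L\ge0$, such that any two $K'$-rapid sequences $\tau,\tau'$ of length $L+1$ determine a cylindrical homeomorphism $\Phi$ of $\Pi$ with the following properties.*

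(1) *$\Phi(W_\eta)$ lies within $\eta'^K$ of $W_{\eta'}$, where $\eta=\tau_L$ and $\eta'=\tau'_L$.*

(2) *$|p_i|\le\tau_j$ if and only if $|\Phi(p)_i|\le\tau'_j$, for all $i,j$.*

*For fixed $L$, $\Phi$ is semialgebraic in $(\tau,\tau',p)$.*

*Proof.* Apply the preceding construction, with exponent $K+1$ and no variables $q$, to polynomials defining the $\eta^K/2$-neighbourhood of $W_\eta$. At stage $i$, adjoin also all $p_i\pm\tau_j$. Treat the $\tau_j$ as coefficients, like $\eta=\tau_L$, so that leading coefficients become nonzero polynomials in $\tau$.

Each member of $\partial\mathcal H$ comes from at most two members of $\mathcal H$. So each polynomial in the construction involves a bounded number of the $\tau_j$. Up to an order-preserving renaming of these variables, only finitely many polynomials occur, for all $L$ together. We can therefore use the same $S$ for all $L$.

For $K'$ large and independent of $L$, no member of $\mathcal H_0$ vanishes at a $K'$-rapid sequence, because one of its monomials dominates the others. All the leading coefficients belong to $\mathcal H_0$.

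By Lemma 2.2, applied to motions $\tau+w$ of small radius, $\Phi_{\tau,\tau'}$ is defined and preserves the signs of all our polynomials when $\tau'$ is near $\tau$. The set of $K'$-rapid sequences is connected. By the composition law, the same holds for all $\tau,\tau'$ in this set. This gives (2), and it gives (1) since $S=\mathrm{id}+O(\eta^{K+1})$. $\square$

## 3. Schemes and strategies

**Definition 3.1.** A *tile* is a continuous semialgebraic map $T_\lambda(z)$ of the variables $(\lambda,z)$, vanishing outside a fixed ball, whose $\mathrm{Lip}^{m+1}$ norm in $z$ is bounded.

It is enough to specify a tile for $\lambda$ in a compact semialgebraic subset of a fixed ball, and for $z$ in a fixed neighbourhood of the ball where it will be used. It can then be extended by a semialgebraic neighbourhood retraction in $\lambda$ and cut-off functions. For example, polynomials of bounded degree with bounded coefficients form a tile.

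**Definition 3.2.** A *scheme* with $\ell$ rounds consists of a constant $\mu\in(0,1/4]$ (the *mesh*), a semialgebraic function $0<\varrho(\eta)\le1$ (the *floor*), and tiles
$$(A_i,A_i',G_i)_{\lambda_i}:\ \mathbb R^{d_i}\to\mathbb R^{d_{i+1}}\times\mathbb R^k,\qquad i=1,\dots,\ell,$$
where $G_i$ is the component in $\mathbb R^k$. A *play* is a point
$$p=(\lambda_1,e_1,u_1,v_1,\dots,\lambda_\ell,e_\ell,u_\ell,v_\ell)$$
of a large fixed cube $\Pi=[-R,R]^N$, where $e_i,u_i\in\mathbb R$ and $v_i\in\mathbb R^{d_{i+1}}$. We call $(\lambda_i,e_i)$ a *move* and $(u_i,v_i)$ a *reply*. Set $U_i=u_1\cdots u_{i-1}$.

Given a play and an *input* $z_1$, $|z_1|\le1$, define the *states*
$$z_{i+1}=\big(A_i(z_i)/u_i,\ A_i'(z_i)\big),$$
where the $i$th tile has parameter $\lambda_i$. Round $i$ is *legal* if the earlier rounds are legal and
$$u_i>0,\qquad \big|u_i-|A_i(z_i)|\big|\le\mu|A_i(z_i)|,\qquad|v_i-z_{i+1}|\le\mu .$$
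The play is *safe* for the input if $|A_i(z_i)|\ge\varrho$ whenever the rounds before $i$ are legal. If all rounds are legal, the *output* is
$$y=\sum_{i=1}^\ell U_i^m\,e_i\,G_i(z_i).$$
A *strategy* prescribes each move as a continuous function of the earlier replies. Its *plays* are those that follow this prescription.

Thus, in each round, we add a term to the output and pass to a smaller scale. The reply tells us approximately the new scale and position. Legal states and replies are bounded, and we take $R$ much larger than their bound.

A scheme is semialgebraic by definition, but a strategy need not be. A cylindrical homeomorphism of $\Pi$ carries the plays of a strategy onto the plays of a strategy.

The *relaxed* scheme has the same tiles, mesh $\mu/2$ and floor $\varrho/2$.

**Lemma 3.3.** *For $K$ large, suppose that $|p'-p|\le C\eta^K$ and that $p$ is safe for an input $z_1$. Then $p'$ is safe for $z_1$ in the relaxed scheme. If $p'$ is legal in the relaxed scheme, then $p$ is legal, and their outputs differ by at most $\eta$.*

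*Proof.* The tiles have a semialgebraic modulus of uniform continuity. Suppose that the rounds before $i$ are legal for both plays, and that the $i$th states differ by a sufficiently high power of $\eta$. Then the two values of $A_i$ differ by a high power of $\eta$, and that for $p$ has norm $\ge\varrho$. So that for $p'$ has norm $\ge\varrho/2$.

If round $i$ is legal for $p'$, then $u_i'\ge\varrho/4$. Hence the next states differ by a high power of $\eta$, and round $i$ is legal for $p$. The result follows by induction. $\square$

### Conversion of a strategy into a function

Fix $m\le s<m+1$. A function $g(t,z)$, with $t$ in an interval of positive numbers, is *regular* if the $\mathrm{Lip}^s$ norms of the maps $(\tau,z)\mapsto g(t_0\tau,z)$, $1\le\tau\le2$, are bounded independently of $t_0$ and of any parameters.

We use the Yomdin–Gromov lemma in the cellular form of Binyamini and Novikov [BN]:

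*A semialgebraic subset of $(0,1)^N$ is a finite union of images of semialgebraic $\mathcal C^{m+1}$ maps, defined on products of $N$ factors $(0,1)$ or $\{0\}$. The derivatives of these maps of orders $\le m+1$ are bounded by a constant. The $j$th component of each map depends only on the first $j$ variables and increases with the $j$th. The number and complexity of the maps are bounded in semialgebraic families.*

**Lemma 3.4.** *Let $F(\lambda,u,z)$ be continuous and semialgebraic, where $\lambda$ lies in a compact semialgebraic set $\Lambda$ and $u\in[u_-,u_+]$, with $0<2u_-\le u_+$. Suppose the maps $F(\lambda,u,\cdot)$ are supported in a fixed ball and have bounded $\mathrm{Lip}^s$ norms. Let $\epsilon>0$. Then there are continuous semialgebraic maps $\varphi(\lambda,t)\in[u_-,u_+]$ and $\widetilde F(\lambda,t,z)$, for $t\in[u_-,u_+]$, such that $\varphi/t$ and $\widetilde F$ are regular, and*
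$$|\varphi/t-1|\le\epsilon,\qquad|\widetilde F(\lambda,t,z)-F(\lambda,\varphi(\lambda,t),z)|\le\eta .$$

*Proof.* We first ignore continuity in $\lambda$. For a small constant $c$, we construct an increasing homeomorphism $\varphi_\lambda$ of $[u_-,u_+]$, of bounded complexity, that moves points by a factor at most $1+c$, and such that $\varphi_\lambda(t)/t$ and $F(\lambda,\varphi_\lambda(t),z)$ are regular.

Subdivide $[u_-,u_+]$ by a geometric progression with ratio between $1+c/3$ and $1+c$. The polynomials of Lemma 2.3 that are nonzero as polynomials in $u$ have a bounded number of complex roots. If $u$ is at distance $\ge cu$ from these roots, the polynomials are steady along the motion $u+w$ of radius $c'u$. So the identity has the required property, except on a bounded number of the intervals.

Rescale an exceptional interval to $[0,1]$. Apply the cellular lemma to the bounded set $Z$ of triples $(u,z,J)$, as in Lemma 2.3. Let $\psi_j$ be the nonconstant first components of the charts, and cut the interval at the endpoints of the first components of all the charts. On each piece, apply the cellular lemma to the curve $u\mapsto(u,(\psi_j^{-1}(u))_j)$, using those $j$ for which this is defined.

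After a further subdivision, each piece has an increasing parametrization $u=\psi(v)$, $0<v<1$, such that $\psi$ and the maps $\psi_j^{-1}\circ\psi$ have bounded derivatives up to order $m+1$. Every point of $Z$ over this piece then lies on a curve $(\psi(v),z(v),J(v))$ in $Z$ with bounded derivatives up to order $m+1$. The last paragraph of the proof of Lemma 2.3 bounds the $\mathrm{Lip}^s$ norm of $F(\lambda,\psi(v),z)$.

Concatenate the parametrizations, giving them equal shares of the exceptional interval. Finally, precompose with a homeomorphism that is stationary to order $m+1$ at the boundedly many junctions. This gives $\varphi_\lambda$, which we can take semialgebraic in $\lambda$.

To obtain continuity, triangulate $\Lambda$ so that $\varphi_\lambda(t)$ is jointly continuous over each open simplex. Retract small neighbourhoods onto the open simplices, keeping the neighbourhoods disjoint for simplices of equal dimension. We get a semialgebraic partition of unity $\chi_1,\dots,\chi_q$, with $q=\dim\Lambda+1$, and continuous semialgebraic maps $\pi_j:\{\chi_j>0\}\to\Lambda$. The functions $\varphi_j(t)=\varphi_{\pi_j(\lambda)}(t)$ are jointly continuous, and we can arrange that
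$$|F(\pi_j\lambda,u,z)-F(\lambda,u,z)|\le\eta/2q .$$

Set $v_j=u_-+(\chi_1+\dots+\chi_j)(u_+-u_-)$. We will traverse $[v_{j-1},v_j]$ by means of $\varphi_j$. Let $[t_j^-,t_j^+]$ be its inverse image under $\varphi_j$. Let $M$ be a convex semialgebraic $\mathcal C^{m+1}$ function equal to $\max(t,1)$ outside $[(1+c)^{-1},1+c]$. Put
$$\zeta_j(t)=t_j^-M(t'/t_j^-)-t_j^+M(t'/t_j^+)+t_j^+,\qquad t'=(1+c)^{-5j}t .$$
Then $\zeta_j$ increases from $t_j^-$ to $t_j^+$. Where it varies, $\zeta_j(t)=(1+O(c))t$ and $|\zeta_j^{(i)}|\le Ct^{1-i}$. Each $\zeta_j$ becomes constant before the next one starts to vary. Define
$$\varphi=u_-+\sum_j\big(\varphi_j(\zeta_j(t))-v_{j-1}\big),$$
$$\widetilde F=F(\lambda,u_-,z)+\sum_j\big(F(\pi_j\lambda,\varphi_j(\zeta_j(t)),z)-F(\pi_j\lambda,v_{j-1},z)\big).$$
The $j$th terms extend continuously by zero where $\chi_j=0$. Both $\varphi/t$ and $\widetilde F$ are regular, and $\varphi=(1+O(c))t$. If each $\pi_j\lambda$ is replaced by $\lambda$, the second expression telescopes to $F(\lambda,\varphi,z)$. $\square$

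**Proposition 3.5.** *Let $s=m+\alpha$, where $0\le\alpha<1$ is rational. Consider a semialgebraic family of strategies, one for each $\eta$, whose plays are safe for all inputs. Suppose that $|e_i|\le CU_i^\alpha$ whenever the rounds before $i$ are legal for some input.*

*Then there is a semialgebraic family $F_\eta$, with bounded $\mathrm{Lip}^s$ norms, with the following property. For each input $z$, $F_\eta(z)$ is within $C\eta$ of the output of a legal play of the strategy.*

*Proof.* Let $h$ denote the replies before round $i$. After legal rounds, $U_i\ge(\varrho/2)^\ell$. So there is a bounded continuous semialgebraic function $\bar e_i(h)$ equal to $e_i/U_i^\alpha$ after legal rounds. The output is $y_1$, where
$$y_i=\bar e_iG_i(z_i)+u_i^sy_{i+1},\qquad y_{\ell+1}=0 .$$

By descending induction, we construct continuous semialgebraic maps $F_i(h,z)$, with bounded supports and bounded $\mathrm{Lip}^s$ norms in $z$. We require that, if $z_i$ is reached legally, then $F_i(h,z_i)$ is within $C\eta$ of $y_i$ for some legal continuation.

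Suppose $F_{i+1}(h,u,v,z)$ is given. Apply Lemma 3.4 to a coordinate of $v$, translated by $2R$, and substitute for $t$ the corresponding translated coordinate of $z$. Do this for each coordinate in turn. We get $F'(h,u,z)$, which is within $C\eta$ of $F_{i+1}(h,u,v,z)$ for some $v$ with $|v-z|\le\mu$.

Apply Lemma 3.4 once more, to $F'$ and $u\in[\varrho/4,R]$, with $\epsilon=\mu$. This gives $\varphi$ and $\widetilde F$. Let $\chi$ be a semialgebraic $\mathcal C^{m+1}$ function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Set
$$\Psi(h,A,A')=\chi(|A|/\varrho)\ \varphi^s\,\widetilde F\big(h,|A|,(A/\varphi,A')\big),\qquad\varphi=\varphi(h,|A|).$$
On a shell $t_0\le|A|\le2t_0$, this is $t_0^s$ times a function of $(A/t_0,A')$ with bounded $\mathrm{Lip}^s$ norm. Hence $\Psi$ has bounded $\mathrm{Lip}^s$ norm in $(A,A')$. Take
$$F_i(h,z)=\bar e_iG_i(z)+\Psi(h,A_i(z),A_i'(z)),$$
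and finally $F_\eta=F_1$. $\square$

## 4. Enlarging local solutions

In Sections 4–6, we fix a closed semialgebraic set $Y\subset\mathbb R^n\times\mathbb R^k$ and a continuous field $a\mapsto P_a$, $a\in\mathbb R^n$, of polynomial maps of degree $\le m$. We assume that $(a,P_a(a))\in Y$ and
$$|D^\beta(P_{a'}-P_a)(a')|\le|a-a'|^{m-|\beta|}\,\omega(|a-a'|),\qquad|\beta|\le m. \tag{4.1}$$
Here $\omega$ is continuous and nondecreasing on $[0,\infty)$, positive on $(0,\infty)$, and $\omega(r)/r^\vartheta$ is nonincreasing for some $\vartheta<1$. Neither $P_a$ nor $\omega$ is assumed semialgebraic.

**Definition 4.1.** A *patch* is a triple $(a,r,D)$, where $0<r\le1$ and $D$ is a compact convex set with $a\in D\subset B(a,r)$. A strategy *solves* the patch if the following hold for each of its plays.

(1) For every $x\in D$, the play is safe for the input $(x-a)/r$. If it is legal, its output $y$ satisfies
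$$\operatorname{dist}\big((x,P_a(x)+r^my),\,Y\big)\le C\eta .$$

(2) $|e_i|\le C\omega(r|U_i|)$ for all $i$.

A *family* of patches consists, for each $\eta$, of patches depending continuously on a parameter in a compact metric space (with the Hausdorff metric for $D$). A scheme *solves the family* if the patches are solved by strategies jointly continuous in the parameter, with a single constant $C$.

It is enough to check (2) when the earlier rounds are legal for some $x\in D$, since $e_i$ can then be truncated. In every construction below, **the new scheme and constants depend only on the old scheme and the constants in the hypotheses, and not on the family.**

**Remark 4.2.** A strategy can record the earlier replies, and any bounded continuous functions of the family parameter, in the $\lambda_i$. It can carry the input $z$ through all rounds, as extra components of the $A_i'$. We can therefore precompose the input with a tile. We can also replace the output $y$ by
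$$g(z)\,y+\omega(r)G(z),$$
where $g$ and $G$ are tiles. To do so, multiply each $G_i$ by $g(z)$. Then replace $e_1$ by $\omega(r)$, and the first output tile by $(e_1/\omega(r))gG_1+G$.

In particular, by (4.1), solvability passes from patches $(a,r,D)$ to patches $(a',r',D')$ with $D'\subset D$ and $r'\asymp r$.

### Crossing finitely many singular points

**Lemma 4.3.** *Consider a family of patches $(a,r,D)$. Let a point $x_0$ and a number $\rho$ depend continuously on the parameter, with $|x_0-a|\le Cr$ and $\eta\le\rho\le Cr$. Put $t(x)=(|x-x_0|^2+\rho^2)^{1/2}$. If, for some constant $\kappa>0$, the family*
$$\big(x,\ \kappa t(x),\ D\cap B(x,\kappa t(x))\big),\qquad x\in D,$$
*is solvable, then so is the original family.*

*Proof.* In the first round, with input $(x-a)/r$, take no components $A_1'$, and take
$$A_1=\frac{(x-x_0,\rho)}r,\qquad e_1=\omega(r),\qquad G_1=\frac{(P_{x_0}-P_a)(x)}{r^m\omega(r)} .$$
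Given the reply $(u,v)$, let $\hat x$ be the point of $D$ nearest to $x_0+ruv'$, where $v'$ consists of the first $n$ coordinates of $v$. If the reply is legal and the mesh is small, then $|x-\hat x|\le\kappa t(\hat x)$ and $ru\in[t(\hat x)/2,2t(\hat x)]$. For other replies, we project $ru$ onto this interval in what follows.

Continue with the strategy for the patch centred at $\hat x$. Its input $(x-\hat x)/\kappa t(\hat x)$ is an affine function of the state $z_2=(x-x_0,\rho)/ru$, with bounded coefficients. Replace its output $y$ by
$$\Big(\frac{\kappa t(\hat x)}{ru}\Big)^my+\frac{(P_{\hat x}-P_{x_0})(x)}{(ru)^m}.$$
By (4.1), the last term is $\omega(ru)$ times a polynomial in $z_2$ with bounded coefficients, so Remark 4.2 applies. The total output $y'$ satisfies
$$P_a(x)+r^my'=P_{\hat x}(x)+(\kappa t(\hat x))^my .$$
Both conditions of Definition 4.1 follow. $\square$

**Definition 4.4.** Let $\delta:\mathbb R^n\to[\eta,1]$ be a $1$-Lipschitz function, given for each $\eta$. It is *admissible on* $B(0,R_0)$ if, for some constant $\kappa\in(0,1]$, the family
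$$\big(a,\ \delta(a),\ B(a,\kappa\delta(a))\big),\qquad|a|\le R_0,$$
is solvable.

The constant function $\eta$ is admissible on every ball: use one round, with $A_1=1$ and output $0$.

**Lemma 4.5.** *Let $\delta$ be admissible on $B(0,R_0)$, and let $L\in\mathbb N$ and $0<\epsilon\le1$. There is a scheme solving every family of patches in $B(0,R_0)$ with the following property. For each patch, there is a set $Z$ of at most $L$ points such that*
$$\epsilon\min\big(r,\operatorname{dist}(x,Z)\big)\le\delta(x)\le r/\epsilon,\qquad x\in D. \tag{4.2}$$
*No continuity of $Z$ is required.*

*Proof.* If $L=0$, then $\delta\asymp r$ on $D$. Apply Lemma 4.3 with $x_0=a$, $\rho=r$ and $\kappa$ small, together with Remark 4.2.

Let $L\ge1$. We can take $Z$ nonempty and, by projection, contained in $D$. Then $\delta\ge(\epsilon/2)\operatorname{dist}(\cdot,Z)$ on $D$. Since $\delta\ge\eta$, this remains true with $\epsilon/4$ for nearby patches. So there is a finite partition of unity $\chi_j$ on the parameter space, and there are sets $Z_j$ of at most $L$ points, such that, where $\chi_j>0$,
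$$\operatorname{dist}(\cdot,Z_j)\le C_1\delta\ \text{ on }D,\qquad\operatorname{diam}Z_j\le3r,\qquad C_1=4/\epsilon .$$
Let $\delta_*=\min_D\delta$, attained at $x_*$. Choose $x_j\in Z_j$, and put
$$\rho_j=\delta_*+\operatorname{diam}Z_j,\qquad x_0=\sum\chi_jx_j,\qquad\rho=\sum\chi_j\rho_j .$$
If $\chi_j>0$, then $Z_j\subset B(x_*,C_1\rho_j)$. Hence $|x_0-x_*|\le C_1\rho$.

By Lemma 4.3 and induction, it is enough to check (4.2), with $L-1$ points and a smaller $\epsilon$, for the patch with centre $x\in D$ and radius $\kappa t$, where $t=t(x)$ and $\kappa$ is small. The upper bound holds because $\delta\le\delta_*+|\cdot-x_*|\le Ct$ on this patch.

For the lower bound, choose $i,j$ with $\chi_i,\chi_j>0$ and $\rho_i\le\rho\le\rho_j$. If $t\ge10C_1\rho$, the patch is at distance $\ge t/2$ from $Z_i$, so $\delta\ge ct$ on it. The same bound holds if $\delta_*\ge t/20C_1$. In the remaining case, $\operatorname{diam}Z_j\ge t/20C_1$. Some point of $Z_j$ is then at distance $\ge\kappa t$ from the patch, and can be omitted. $\square$

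### Thickening a slice

A *box* is a quadruple $b=(a,P,r,E)$, where $P$ is a polynomial map of degree $\le m$ and $r,E>0$. We identify it with the transformation
$$(z,y)\mapsto\big(a+rz,\ P(a+rz)+r^mEy\big).$$
Boxes form a group. As coordinates we use $a$, $P^\beta=D^\beta P(a)$, $r$ and $E$. The product is polynomial in these coordinates, and $b^{-1}b'$ has coordinates
$$\frac{a'-a}r,\qquad\frac{D^\beta(P'-P)(a')}{r^{m-|\beta|}E},\qquad\frac{r'}r,\qquad\frac{E'}E .$$
Write $b(a,r)=(a,P_a,r,\omega(r))$. Fix a compact neighbourhood $\Gamma$ of the identity, convex in our coordinates.

Let $I\subset\{1,\dots,n\}$, and write $x_I=(x_i)_{i\in I}$. For a nonzero polynomial $H(\eta,b,x_I)$, put
$$H_b(g,w)=H(\eta,\ bg,\ a_I+rw).$$
For small $\eta$, this is a nonzero polynomial in $(g,w)$ of bounded degree. We use $\|\cdot\|$ for the supremum over $g\in\Gamma$, $|w|\le1$. Given $a$ and $r$, define the slab
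$$D(\kappa,\theta)=\{x:\ |x-a|\le\kappa r,\ |x_I-a_I|\le\theta r\}.$$

**Proposition 4.6.** *Fix $I$, $R_0$, $\kappa\in(0,1]$, a scheme, and the constant in Definition 4.1. There is a nonzero polynomial $H$ such that, for every $\epsilon>0$, there are a second scheme and $c\in(0,1/2]$ with the following property.*

*Suppose that the first scheme solves a family $(a,r,D(\kappa,\theta))$, where $|a|\le R_0$, $r\ge\eta/2$ and $\eta^2\le\theta\le1$. Let $\theta$, $\chi\in[0,c]$ and $g\in\Gamma$ depend continuously on the parameter, and suppose that*
$$|H_b(g,0)|\ge\epsilon\|H_b\|,\quad b=b(a,r),\qquad\text{wherever }\chi>0. \tag{4.3}$$
*Then the second scheme solves the family $(a,r,D(\kappa/8,\ \theta/8+\chi))$.*

*Proof.* **The polynomial.** We describe a box $b=(a,P,r,E)$ relative to a reference box $b'$. Let $q=(b',a_I)$. Let $\gamma$ consist of the coordinates of $b'^{-1}b$ other than the $I$-coordinates of its centre. Then $(q,\gamma)$ determines $b$.

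Our boxes $b(a,r)$ lie in the compact semialgebraic set $\mathcal K_\eta$ of boxes with coordinates bounded by a constant and $r,E\ge\eta^2$. Let $W_\eta$ be the semialgebraic set of $(q,\gamma,\theta,p)$ such that:

- $b\in\mathcal K_\eta$, $b^{-1}b'\in\Gamma$, $\eta^2\le\theta\le1$ and $p\in\Pi$;
- $p$ satisfies Definition 4.1(1) on $D(\kappa,\theta)$, with $P$ in place of $P_a$.

Take $K$ large. Apply Proposition 2.4, with exponent $K+1$, base variables $q$ and remaining variables $(\gamma,\theta,p)$. For $\mathcal H$, take polynomials defining the $\eta^K$-neighbourhood of $W_\eta$, together with the polynomials in $(\eta,\lambda_i)$ that Lemma 2.3 provides for the tiles. Let $H$ be the product of the members of $\mathcal H_0$.

**The motion.** Suppose $(b,g)$ satisfies the inequality in (4.3), and set $b'=bg$. Norms of polynomials of bounded degree are multiplicative up to constants, so $|h_b(g,0)|\ge c_1\|h_b\|$ for each $h\in\mathcal H_0$. Thus $\mathcal H_0$ is steady along the motion
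$$q(w)=(b',\ a_I+rw)$$
of a fixed radius, depending on $\epsilon$.

Proposition 2.4 gives motions $\gamma(w)$ and $\theta(w)$, and hence boxes $b(w)=(a(w),P(w),r(w),E(w))$. The coordinates of $b^{-1}b(w)$ are bounded and holomorphic, $r(w)$ and $\theta(w)$ are steady, and $a_I(w)=a_I+rw$. We also get cylindrical homeomorphisms $p\mapsto p(w)$ of $\Pi$, for real $w$. Every coordinate of $p(w)$ is steady.

Replace the coordinates after $\lambda_i$ by zero in $(q(w),\gamma(w),\theta(w),p(w))$. The result is again one of the motions of Proposition 2.4, since zero coordinates remain zero. Apply $S$ to it, and let $\lambda_i^*(w)$ be the $\lambda_i$-component. Then $\lambda_i^*(w)=\lambda_i(w)+O(\eta^{K+1})$, and it depends only on the part of the play up to $\lambda_i$. By Lemma 2.3, the $i$th tile with parameter $\lambda_i^*(w)$ has bounded $\mathrm{Lip}^{m+1}$ norm jointly in $w$ and the state.

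Let $p^*(w)$ be $p(w)$ with each $\lambda_i(w)$ replaced by $\lambda_i^*(w)$. Suppose $p$ is a play of the given strategy. Then the starting point of the motion lies in $W_\eta$. Signs are preserved along the motion, so $(q(w),\gamma(w),\theta(w),p^*(w))$ lies within $C\eta^K$ of $W_\eta$. By Lemma 3.3, $p^*(w)$ is safe in the relaxed scheme for all inputs with
$$|z|\le\kappa,\qquad|z_I|\le\theta(w)/2. \tag{4.4}$$
Moreover, any resulting output $y$ satisfies
$$\operatorname{dist}\big((x,P(w)(x)+r(w)^my),Y\big)\le C\eta,\qquad x=a(w)+r(w)z. \tag{4.5}$$

**The new strategy.** For $x\in D(\kappa/8,\theta/8+\chi)$, put
$$\zeta=\frac{x-a}r,\qquad w=\frac{\chi\,\zeta_I}{\theta/8+\chi},\qquad z=\frac{x-a(w)}{r(w)} .$$
Then $|w|\le\chi$ and $|\zeta_I-w|\le\theta/8$, so (4.4) holds if $c$ is small. To define the formulas for all $\zeta$, compose $w$ with a fixed semialgebraic $\mathcal C^{m+1}$ map into the ball of radius $2c$ that is the identity on the ball of radius $c$. When $\chi=0$, only $w=0$ occurs and (4.3) is not needed.

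The new input $\zeta$ is carried through all rounds. The new strategy builds an auxiliary play $p$ of the old strategy, and imitates $p^*(w)$ on the input $z$. We mark the new moves, replies and states with tildes.

Suppose $p$ has been determined up to the move $(\lambda_i,e_i)$. The state $z_i$ of $p^*(w)$ is a function of the new state: $z_1=z$, and for $i>1$ we multiply the first block of $\tilde z_i$ by $\tilde u_{i-1}/u_{i-1}(w)$. We play $\tilde e_i=|e_i|+\eta^{K_1}$, with $K_1$ large, and the tile
$$\Big(A_i,\quad(A_i',\zeta),\quad\frac{e_i(w)}{\tilde e_i}\prod_{j<i}\Big(\frac{u_j(w)}{\tilde u_j}\Big)^m\,G_i\Big), \tag{4.6}$$
evaluated at the parameter $\lambda_i^*(w)$ and the point $z_i$.

Let $(\tilde u_i,\tilde v_i,\tilde\zeta)$ be the reply. Project $(\tilde u_i,\tilde v_i)$ onto the part of the old cube where $\tilde u_i\ge\varrho/8$. Let $\hat w_i$ be the projection of $\chi\tilde\zeta_I/(\theta/8+\chi)$ onto the ball of radius $\chi$. Since $p\mapsto p(\hat w_i)$ is cylindrical, there is a unique old reply $(u_i,v_i)$ such that
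$$\big(u_i(\hat w_i),v_i(\hat w_i)\big)=(\tilde u_i,\tilde v_i).$$
The old strategy now determines the next move.

The maps (4.6) have bounded $\mathrm{Lip}^{m+1}$ norms, by the joint bound above and Cauchy's estimates. They depend continuously and semialgebraically on $b,g,\theta,\chi$, the partial play, and the $\hat w_j$. These parameters range over a compact semialgebraic set, on which $u_j(\hat w_j)\ge\varrho/8$ and either $\chi=0$ or the inequality in (4.3) holds. So (4.6) defines tiles, and the new strategies are continuous in the family parameter.

Let $\tilde\mu$ be the new mesh. A legal reply satisfies $|\hat w_i-w|\le\tilde\mu$, and therefore
$$|u_i(w)/\tilde u_i-1|+|v_i(w)-\tilde v_i|\le C\tilde\mu .$$
If $\tilde\mu$ is small, it follows by induction that legal new rounds correspond to legal rounds of $p^*(w)$ in the relaxed scheme. The projections do not alter legal replies. Hence the new plays are safe with floor $\varrho/2$, and by (4.6) they have the same output as $p^*(w)$.

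Since $\tilde u_j\asymp u_j$, condition (2) of Definition 4.1 holds after legal rounds. The term $\eta^{K_1}$ is harmless, because $\omega(r\tilde U_i)$ is then bounded below by a fixed power of $\eta$.

Finally, use Remark 4.2 to replace the output $y$ by
$$(r(w)/r)^my+(P(w)-P_a)(x)/r^m .$$
The last term is $\omega(r)$ times a tile, since $b^{-1}b(w)$ is bounded and holomorphic. Now (4.5) gives condition (1). $\square$

## 5. Paratangent planes

We now attach to a semialgebraic set of boxes a finite invariant, which will decrease at each step of the induction.

For a box $b$, write
$$b^\flat=\big(a,(P^\beta)_{|\beta|<m}\big),\qquad b^\sharp=(P^\beta)_{|\beta|=m},$$
and let $\mathfrak n$ be the vector space of the $b^\flat$. The coordinates of $a$ are *horizontal* and have degree $1$. The coordinates of $P^\beta$ are *vertical* and have degree $m-|\beta|$.

The *velocity* of a curve of boxes is the element
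$$\Big(\frac{\dot a}r,\ \Big(\frac{\dot P^\beta-\sum_iP^{\beta+(i)}\dot a_i}{r^{m-|\beta|}E}\Big)_{|\beta|<m}\Big)$$
of $\mathfrak n$, where $(i)$ is the $i$th unit multiindex. Its *top velocity* is $\dot b^\sharp/E$. Both are invariant under left multiplication by a fixed box. The phrase "bounded velocity" will include the top velocity.

For $h\in\mathfrak n$, consider the curve from the identity with $r=E=1$, $b^\sharp=0$ and constant velocity $h$. Let $\exp h$ be its value of $b^\flat$ at time $1$. Each coordinate of $\exp h$ is the corresponding coordinate of $h$ plus a polynomial in coordinates of lower degree. The map $\exp$ commutes with the dilations defined by the degrees, and with multiplication of all vertical coordinates by a constant.

We say that $b'$ lies *under* $b$ if the coordinates of $b^{-1}b'$ satisfy
$$|a|\le1,\qquad|P^\beta|\le1\ \ (|\beta|\le m),\qquad r\le E\le1 .$$
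By (4.1), $b(a',r')$ lies under $b(a,r)$ whenever $|a-a'|\le r$ and $r'\le r$. If $\mathcal B=(\mathcal B_\eta)$ is a semialgebraic set of boxes, let $\mathcal B^+$ be the set of boxes that have a member of $\mathcal B$ under them.

**Definition 5.1.** A graded subspace $T\subset\mathfrak n$ is a *paratangent plane* of $\mathcal B$ if there is $C$ with the following property. For every $\epsilon>0$, there are $\eta<\epsilon$ and a box $b_0$ with $r(b_0)\le1$ such that, for each $h\in T$ with $|h|\le1$, some $g\in b_0^{-1}\mathcal B_\eta$ satisfies
$$|g^\flat-\exp h|\le\epsilon,\qquad|g^\sharp|\le C,\qquad E(g)\le C,\qquad r(g)\le\epsilon E(g). \tag{5.1}$$
Let $T_d$ be the part of $T$ of degree $d$, and let $V(T)\subset\mathbb R^n$ be the horizontal projection of $T$. Set
$$\deg T=\sum_d d\dim T_d,\qquad\operatorname{rk}T=\deg T-\frac{\dim V(T)}{n+1}.$$
We say that $T$ has *type* $(\operatorname{rk}T,I)$ if $I$ indexes a Plücker coordinate of $V(T)$ of largest absolute value. (If $V(T)=0$, then $I=\emptyset$.)

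There are finitely many possible types. By the group law, $\mathcal B^+$ has the same paratangent planes as $\mathcal B$.

If a type occurs, it occurs with $C=1$. Indeed, if $C>1$, multiply $E(b_0)$ by $C$ and divide $r(b_0)$ by $C$. This replaces $T$ by its image under division of the vertical coordinates by $C$.

For a set $S$ of coordinates of $\mathfrak n$, let $\deg S$ be the sum of their degrees. Let $\operatorname{rk}S$ be $\deg S$ minus $1/(n+1)$ for each horizontal coordinate in $S$.

We will consider semialgebraic functions $\psi(t,u)$, where $t\to0^+$ and $u$ lies in an open set. By Puiseux's theorem with parameters [P], after shrinking the domain, either $\psi=0$ or
$$\psi=t^e\psi_0(t^{1/q},u),$$
with $e$ rational and $\psi_0$ analytic and nonzero up to $t=0$. We shrink the domain without comment. Thus $\partial_u\psi=O(\psi)$, and finite limits as $t\to0$ commute with $\partial_u$. A *field* means a vector field in $u$ with bounded semialgebraic coefficients depending on $(t,u)$. The parameter $\eta=\eta(t)\to0$ is always independent of $u$.

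Given $0\le e_2<e_1$, define *weights* $w_\nu=e_1$ for the horizontal coordinates, and $w_\nu=de_1+e_2$ for the vertical coordinates of degree $d$.

**Lemma 5.2.** *Let $b(t,u)\in\mathcal C_{\eta(t)}$ be semialgebraic. Let $\bar b$ be obtained from $b$ by replacing $(r,E)$ by semialgebraic functions $(\bar r(t),\bar E(t))$, where*
$$\bar r\le1,\qquad r\asymp t^{e_1}\bar r,\qquad E\asymp t^{e_2}\bar E,\qquad 0\le e_2<e_1 .$$
*Suppose that $\bar b$ has bounded velocities along fields $X_1,\dots,X_d$, and that their limits form a basis of a subspace $\Lambda\subset\mathfrak n$.*

*Then, at a generic $u$, the span $T'$ of the parts of highest weight of the vectors of $\Lambda$ is a paratangent plane of $\mathcal C$. If $S$ is a system of coordinates on $\Lambda$, then $\deg T'\ge\deg S$. If also $e_2>0$, then $\operatorname{rk}T'\ge\operatorname{rk}S$.*

*Proof.* Order the coordinates by decreasing weight. By linear combinations with coefficients depending on $u$, put the limit velocities in echelon form. Let $w_j$ be the weight of the $j$th pivot.

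For a small rational $\sigma>0$, replace $(\bar r,\bar E)$ by $(t^{\sigma e_1}\bar r,t^{\sigma e_2}\bar E)$, and $X_j$ by $t^{\sigma w_j}X_j$. The old velocities converge at a rate $O(t^c)$. So the new velocities converge, locally uniformly in $u$, to a basis of $T'$. The new top velocities tend to $0$, because $w_j>e_2$. The coefficients of the new fields also tend to $0$.

Fix $u_0$, and let $b_0$ be the new box $\bar b(t,u_0)$. Given $h\in T'$, $|h|\le1$, integrate the corresponding constant combination of the new fields for time $1$, starting at $u_0$. The trajectory stays within $o(1)$ of $u_0$. By continuous dependence for differential equations, its endpoint $u$ satisfies
$$(b_0^{-1}b(t,u))^\flat\to\exp h,\qquad(b_0^{-1}b(t,u))^\sharp\to0,$$
uniformly in $h$. The remaining coordinates are comparable to $t^{(1-\sigma)e_1}$ and $t^{(1-\sigma)e_2}$. This gives (5.1). The space $T'$ is graded by weight, hence by degree.

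For each $w$, the part of $T'$ of weight $\ge w$ has dimension equal to the rank of the projection of $\Lambda$ onto the coordinates of weight $\ge w$. This is at least the number of such coordinates in $S$. The inequalities follow, since the degree of a coordinate is a nondecreasing function of its weight, and so is its rank when $e_2>0$. $\square$

For the rest of this section, suppose that $\mathcal B$ has paratangent planes. Let $\mathsf r$ be their largest rank, and let $(\mathsf r,I)$ be a type that occurs. A semialgebraic subset of $\mathcal B^+$ is *negligible* if it has no paratangent plane of type $(\mathsf r,I)$.

A *probe* is a semialgebraic map $b(t,u)\in\mathcal B^+_{\eta(t)}$ of the following kind. The variable $u=(h,v)$ lies in an open subset of $T\times\mathbb R^e$, where $T$ is graded of type $(\mathsf r,I)$. There is a semialgebraic box $b_0(t)$, with $r(b_0)\le1$, such that $g=b_0^{-1}b$ satisfies
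$$g^\flat\to\exp h,\qquad g^\sharp=O(1),\qquad E(g)=O(1),\qquad r(g)=o(E(g)).$$

**Lemma 5.3.** *Let $\mathcal C^\kappa\subset\mathcal B^+$, $0<\kappa<1$, be a semialgebraic family of sets, none of them negligible. Then there is a probe with $b(t,u)\in\mathcal C^t_{\eta(t)}$.*

*Proof.* Apply semialgebraic choice to Definition 5.1, with $C=1$ and $\epsilon=\kappa=t$. We obtain $\eta(t)$, $b_0(t)$, planes $T_t$ of type $(\mathsf r,I)$, and boxes satisfying (5.1).

The limit $T$ of the $T_t$ is a paratangent plane of $\mathcal B^+$ of the same degree, and $\dim V(T)\le\dim V(T_t)$. Equality holds because $\mathsf r$ is maximal. Hence $V(T_t)\to V(T)$, and $T$ has type $(\mathsf r,I)$. Parametrize $T_t$ by orthogonal projection from $T$. $\square$

The next lemma says that maximality of the rank prevents a probe from tilting as the scale decreases.

**Lemma 5.4.** *Let $b$ be a probe. Let $S=I\cup S'$, where $S'$ is a system of vertical coordinates on the vertical subspace of $T$.*

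(1) *There are fields $X_\nu$, $\nu\in S$, with coefficients tending to $0$, along which $b$ has bounded velocities. The $S$-components of these velocities form the identity matrix. Their limits span a space with horizontal projection $V(T)$.*

(2) *If $b$ takes its values in a fixed semialgebraic set $\mathcal C\subset\mathcal B^+$, then $\mathcal C$ is not negligible.*

*Proof.* Note that $\deg S=\deg T$ and $\operatorname{rk}S=\mathsf r$. We have $r(g)\asymp t^{e_1}$ and $E(g)\asymp t^{e_2}$, with $0\le e_2<e_1$. For rational $\sigma\in[0,1]$, let $b^{(\sigma)}$ be $b$ with $(r,E)$ replaced by
$$\big(t^{\sigma e_1}r(b_0),\ t^{\sigma e_2}E(b_0)\big).$$

The velocity of $b^{(0)}$ in a direction $h'\in T$ is bounded, and its limit has the same horizontal part as $h'$. If $h'$ is vertical and homogeneous, the limit is $h'$ plus terms of higher degree. So $S$ is a system of coordinates on the space of limit velocities. Choose fields $X^0_\nu$, $\nu\in S$, tangent to $T$, whose velocities have $S$-components equal to the identity matrix.

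Let $M(\sigma)$ be the matrix of velocities of $b^{(\sigma)}$ along the fields $t^{\sigma w_\nu}X^0_\nu$. Then
$$M_{\nu'\nu}(\sigma)=t^{\sigma(w_\nu-w_{\nu'})}M_{\nu'\nu}(0).$$
The top velocities remain bounded, since $w_\nu>e_2$.

We claim that $M(1)$ is bounded. Otherwise, let $\sigma<1$ be the largest value for which $M(\sigma)$ is bounded. Some entry of $M(\sigma)$ with $w_{\nu'}>w_\nu$ has a nonzero limit. Then $S''=(S\setminus\{\nu\})\cup\{\nu'\}$ is a system of coordinates on the span of the limit columns.

Apply Lemma 5.2 with $\bar b=b^{(\sigma)}$. If $e_2>0$, we get a paratangent plane of $\mathcal B^+$ of rank at least $\operatorname{rk}S''>\mathsf r$. If $e_2=0$, we get one of degree at least $\deg S''\ge\deg S+1$, so again of rank greater than $\mathsf r$. This contradiction proves the claim.

Horizontal coordinates have the least weight. For $\nu\in I$, the horizontal part of the $\nu$th column is independent of $\sigma$. For $\nu\in S'$, it tends to $0$ when $\sigma=0$, because $V(T)$ is a graph over the $I$-coordinates, and hence for all $\sigma$. So the limit columns always span a space with horizontal projection $V(T)$. Taking $\sigma=1$ and multiplying the fields by factors $\asymp1$, we obtain (1).

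Since $M(0)$ and $M(1)$ are bounded, the entries of $M(1/2)$ with $w_{\nu'}\ne w_\nu$ tend to $0$. Its limit columns therefore span a space graded by weight, of type $(\mathsf r,I)$. Lemma 5.2 gives (2). $\square$

We need one more definition. Consider a box $b=(a,P,r,E)$, a number $\kappa>0$, a point $x$ with $x_I=a_I$, and a polynomial map $Q$ of degree $\le m$. Let $\Delta(b,\kappa,x,Q)$ be the set of $\rho>0$ for which there is a box $b'=(a',P',\rho,E')$ under $b$ such that
$$a'_I=a_I,\qquad|a'-x|=\rho,\qquad(x,Q,\rho,E')\text{ lies under }b',\qquad(a',P',\kappa\rho,E')\in\mathcal B^+ .$$
Roughly, these are the distances from $x$ at which the slice meets much smaller boxes of $\mathcal B$.

**Proposition 5.5.** (1) *A finite union of negligible sets is negligible.*

(2) *For every nonzero polynomial $H(\eta,b,x_I)$, there is $\kappa>0$ such that the set*
$$\mathcal E(H,\kappa)=\{b\in\mathcal B^+:\ \|H_b(\cdot,0)\|<\kappa\|H_b\|\}$$
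*is negligible.*

(3) *There is $\kappa\in(0,1)$ such that the following set is negligible:*
$$\mathcal A(\kappa)=\{b\in\mathcal B^+:\ \text{some }\Delta(b,\kappa,x,Q)\text{ contains an interval }[\rho,2\rho]\}.$$

*Proof.* (1) Otherwise, Lemma 5.3 gives a probe in the union. After shrinking, it lies in one of the sets, contrary to Lemma 5.4(2).

(2) Otherwise, there is a probe with $b\in\mathcal E(H,t)$. Let $\bar H$ be the limit of $H_b/\|H_b\|$ at a generic $u$. Then $\bar H\ne0$ and $\bar H(\cdot,0)=0$.

Let $X=X_\nu$, $\nu\in I$, be a field of Lemma 5.4(1). Its coefficients tend to $0$, so $X\psi=o(\psi)$ for every semialgebraic $\psi$. In particular,
$$XH_b=o(\|H_b\|),\qquad Xr=o(r),\qquad XE=o(E).$$
On the other hand, differentiation of the definition of $H_b$ gives
$$XH_b=D_\nu H_b+\partial_{w_\nu}H_b+\frac{Xr}r\,w\cdot\partial_wH_b .$$
Here $D_\nu$ is an infinitesimal left translation in $g$. It is a polynomial vector field with bounded coefficients, because the velocity of $b$ is bounded.

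In the limit, $\partial_{w_\nu}\bar H=-\bar D_\nu\bar H$ for all $\nu\in I$, where $\bar D_\nu$ involves only $g$. Hence all derivatives of $\bar H$ in $w$ vanish at $w=0$, a contradiction.

(3) Otherwise, there is a probe $b(t,u)\in\mathcal A(t)$. Choose $x,Q,\rho$ semialgebraically in $(t,u)$. For $v\in(1,2)$, choose a box $b'(t,u,v)$ of radius $v\rho$ as in the definition of $\Delta$. Since $b'$ lies under $b$ and belongs to $\mathcal B^+$, it is a probe with the same $T$. Take the fields $X_\nu$ of Lemma 5.4(1) for $b'$.

Let $\bar r(t)\le 1$ and $\bar E(t)$ be semialgebraic and comparable to $r(b')$ and $E(b')$. The box $(x,Q,\bar r,\bar E)$ is independent of $v$, and the coordinates of $b'$ relative to it are bounded. Hence $b'$ has bounded velocity along $\partial_v$.

The $I$-components of this velocity vanish. Its horizontal part has a nonzero limit, since $|a'-x|=v\rho$. As $V(T)$ is a graph over the $I$-coordinates, this limit velocity is independent of those along the $X_\nu$. Their span therefore has a system of coordinates strictly containing $S$.

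Apply Lemma 5.2 to the boxes $(a',P',tv\rho,E')\in\mathcal B^+$, with $(\bar r,\bar E)$ as above, $e_1=1$ and $e_2=0$. We obtain a paratangent plane of degree at least $\deg S+1$. This contradicts the maximality of $\mathsf r$. $\square$

## 6. Semialgebraic solutions

For a semialgebraic set of boxes $\mathcal B$, define the $1$-Lipschitz function
$$\delta_{\mathcal B}(a)=\min\Big(1,\ \inf\{r'+|a-a'|:\ b(a',r')\in\mathcal B_\eta\}\Big).$$

**Proposition 6.1.** *Suppose that $\delta\ge\delta_{\mathcal B}$ is admissible on $B(0,R_0+1)$, and that $\mathcal B$ has paratangent planes. Then there are a semialgebraic set $\mathcal B'\subset\mathcal B^+$ with strictly fewer types of paratangent planes, and a function $\delta'\ge\delta_{\mathcal B'}$ admissible on $B(0,R_0)$.*

*Proof.* Choose $(\mathsf r,I)$ as in Section 5, and $\kappa$ as in Proposition 5.5(3). Take $\epsilon>0$ with $(2\epsilon)^{1-\vartheta}\le\kappa$.

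**Slices have boundedly many singular points.** We claim that there is $L$ with the following property. If $r\le1$ and $b=b(a,r)\in\mathcal B^+\setminus\mathcal A(\kappa)$, then there is a set $Z$ of at most $L$ points such that
$$\delta\ge\epsilon\operatorname{dist}(\cdot,Z)\quad\text{on }\ \Sigma=\{x:\ x_I=a_I,\ |x-a|\le r/4\}. \tag{6.1}$$

Let $x_1$ minimize $\delta$ on $\Sigma$. Let $x_{j+1}$ minimize $\delta$ on
$$\{x\in\Sigma:\ \delta(x)\le\epsilon\operatorname{dist}(x,\{x_1,\dots,x_j\})\},$$
as long as this set is nonempty. We have to bound the number of steps. The values $\delta(x_j)$ are nondecreasing, so $\delta(x_j)\le\epsilon|x_i-x_j|$ for all $i\ne j$.

Put $\rho=|x_i-x_j|$. Since $\delta_{\mathcal B}\le\delta$, there is $b(a',r')\in\mathcal B$ with $r'+|a'-x_j|\le2\epsilon\rho$. By (4.1) and the choice of $\epsilon$, it lies under $(x_j,P_{x_j},\kappa\rho,\omega(\rho))$. So the box $b(x_j,\rho)$ shows that
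$$|x_i-x_j|\in\Delta(b,\kappa,x_i,P_{x_i}).$$

The sets $\Delta$ form a semialgebraic family, so each has at most $L_0$ components, for some $L_0$. Any sufficiently large finite subset of $\mathbb R^n$ contains a point from which $L_0+1$ others lie at distances with successive ratios $\ge2$. (Pass repeatedly to a subset with a fixed proportion of the points and at most one eighth of the diameter, and take a point of the last subset.) Too many steps would therefore put an interval $[\rho,2\rho]$ in some $\Delta$. This proves the claim.

**The set $\mathcal B'$.** Consider patches $(a,r,D(1/8,\theta))$ such that
$$|a|\le R_0,\quad r\le\tfrac12,\quad\delta(a)\le2r,\quad\eta\le\theta\le1,$$
and one of the following holds:

(i) $\delta(a)\ge r/4$;

(ii) $\theta=\eta$ and $b(a,r)\in\mathcal B^+\setminus\mathcal A(\kappa)$.

These patches satisfy (4.2) with fixed constants. In case (i), $\delta\ge r/8$ on the patch. In case (ii), we use (6.1) and the fact that the patch lies within $\eta/2\le\delta/2$ of $\Sigma$. By Lemma 4.5, one scheme $\mathcal S_0$ solves all families of such patches.

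For $j=0,\dots,n$ in turn, make the following choices. Let $H^j$ be the polynomial of Proposition 4.6 for $\mathcal S_j$ and the slabs $D(8^{-j-1},\cdot)$. Choose $\kappa_j$ so that $\mathcal E(H^j,\kappa_j)$ is negligible. Let $\mathcal S_{j+1}$ and $c_j$ be given by Proposition 4.6, with $\kappa_j/2$ in place of $\epsilon$. Set
$$\mathcal B'=\mathcal A(\kappa)\cup\bigcup_{j=0}^n\mathcal E(H^j,\kappa_j),\qquad\delta'=\max(\delta,\delta_{\mathcal B'}).$$
By Proposition 5.5, $\mathcal B'$ is negligible, so it has fewer types than $\mathcal B$.

**Admissibility of $\delta'$.** For $|a|\le R_0$, put $r=\delta'(a)/2$ and $b=b(a,r)$. If $\delta(a)<r$, then $\delta_{\mathcal B}(a)<r$ and $\delta_{\mathcal B'}(a)=2r$. Hence $b\in\mathcal B^+\setminus\mathcal B'$.

Choose a continuous $\theta(a)\in[\eta,1]$, equal to $\eta$ where $\delta\le r/4$ and to $1$ where $\delta\ge r/2$. Then $\mathcal S_0$ solves the family $(a,r,D(1/8,\theta))$.

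Let $\Omega=\{a:\ |a|\le R_0,\ \delta(a)\le r/2\}$. For each point of $\Omega$ and each $j$, there is $g\in\Gamma$ such that
$$|H^j_b(g,0)|\ge\tfrac12\kappa_j\|H^j_b\| \tag{6.2}$$
on a neighbourhood of that point. Cover the compact set $\Omega\subset\mathbb R^n$ by $n+1$ finite collections of small compact sets, the sets in each collection being disjoint. We obtain continuous functions $\chi_j(a)\in[0,c_j]$ and $g_j(a)\in\Gamma$ such that (6.2) holds with $g=g_j$ wherever $\chi_j>0$, and such that some $\chi_j$ equals $c_j$ at each point of $\Omega$. (Take $g_j$ locally constant on the support of $\chi_j$, and extend it using the convexity of $\Gamma$.)

Apply Proposition 4.6 successively with $(\chi_0,g_0),\dots,(\chi_n,g_n)$. The final value of $\theta$ is bounded below by a positive constant: outside $\Omega$ we started with $\theta=1$, and on $\Omega$ some step added $c_j$. So the final slabs contain the balls $B(a,c\,\delta'(a))$. By Remark 4.2, $\delta'$ is admissible. $\square$

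**Corollary 6.2.** *The patch $(0,1,B(0,1))$ is solvable.*

*Proof.* Start with $\delta=\eta$ and $\mathcal B_\eta=\{r=\eta\}$, on a sufficiently large ball. There are finitely many types. So finitely many applications of Proposition 6.1 give a set $\mathcal B$ without paratangent planes, and a function $\delta\ge\delta_{\mathcal B}$ admissible on $B(0,1)$.

Then $\delta_{\mathcal B}\ge c$ for small $\eta$. Otherwise, there would be boxes $b(a',r')\in\mathcal B_\eta$ with $r',\eta\to0$. Taking $b_0=b(a',1)$, we would find that $T=0$ is a paratangent plane. Now apply Lemma 4.5 with $L=0$. $\square$

**Proof of Theorem 1.1.** The approximation statement follows from the existence statement, by intersecting $Y_x$ with a small closed ball about the value of a polynomial approximating $f$.

We can assume that $X\subset B(0,1)$ and that $f$ has compact support. Let $M$ be a Lipschitz constant of $f$. Replace $Y$ by
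$$\{(x,y)\in\mathbb R^n\times\mathbb R^k:\ \operatorname{dist}(y,Y_{x'})\le M|x-x'|\text{ for all }x'\in X\}.$$
This set is closed and semialgebraic, and contains the graph of $f$. Its fibres over $X$ lie in the original ones.

Let $P_a$ be the Taylor polynomial of order $m$ of $f$ at $a$. Then (4.1) holds with a bounded function $\omega_0$ tending to $0$ at $0$. The function
$$\omega(r)=\sqrt r+\sup_{r'>0}\ \omega_0(r')\min\big(1,\sqrt{r/r'}\big)$$
satisfies the assumptions of Section 4, and $\omega(0)=0$.

Take the scheme of Corollary 6.2. Let $W_\eta\subset\Pi$ be the semialgebraic set of plays that satisfy Definition 4.1(1) for the patch $(0,1,B(0,1))$. For each small $\eta$, there is a strategy whose plays lie in $W_\eta$ and satisfy $|e_i|\le C\omega(|U_i|)$. Fix $K$ large. We deform these strategies twice.

**First we replace $\omega$ by a power.** Let $K'$ be a large constant given by Proposition 2.5 for $W$ and $K$. Choose an infinite $K'$-rapid sequence $\tau_j$, decreasing so fast that
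$$C\omega(R^\ell\tau_{j+1})\le\tau_j .$$
Let $\tau_0'=\tau_0$ and $\tau'_{j+1}=(\tau_j')^{K'}$. For any large $L$, Proposition 2.5 carries the strategy for $\eta=\tau_L$ to a strategy for $\eta=\tau'_L$. The plays of the latter lie within $\eta^K$ of $W_\eta$. Writing $u=\min_{l<i}|u_l|$, they also satisfy
$$u\le\tau'_{j+1}\ \Longrightarrow\ |e_i|\le\tau'_j,\qquad j<L .$$
Thus $|e_i|\le C\max(u,\eta)^{1/K'^2}$, with $C$ independent of $L$. Since $\varrho$ is at least a power of $\eta$, there is a rational $\alpha\in(0,1)$, independent of $L$, such that
$$|e_i|\le CU_i^\alpha\qquad\text{whenever }u_1,\dots,u_{i-1}\ge\varrho/8. \tag{6.3}$$

Let $W'_\eta$ be the semialgebraic set of plays that are within $\eta^K$ of $W_\eta$ and satisfy (6.3). We have shown that, for arbitrarily small values of $\eta$, some strategy has all its plays in $W'_\eta$.

**Next we make the strategies semialgebraic.** Let $W''_\eta$ be the $\eta^K$-neighbourhood of $W'_\eta$ in $\Pi$. Fix one of the above values $\eta_0$, small enough for Proposition 2.5 to apply to $W''$ with $L=0$. Approximate the strategy for $\eta_0$ uniformly by polynomials, projecting their values to the cube. We get a semialgebraic strategy whose plays lie in $W''_{\eta_0}$.

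Proposition 2.5 carries this single strategy to a semialgebraic family of strategies, for all $0<\eta\le\eta_0$. Their plays lie within $2\eta^K$ of $W'_\eta$. By Lemma 3.3, they satisfy Definition 4.1(1) in the relaxed scheme. After legal rounds, all the $u_l$ are at least $\varrho/4$. So (6.3) gives $|e_i|\le CU_i^\alpha$, since $K$ is large.

Proposition 3.5 now gives a semialgebraic family $F_\eta$, bounded in $\mathrm{Lip}^{m+\alpha}$, such that
$$\operatorname{dist}\big((x,P_0(x)+F_\eta(x)),Y\big)\le C\eta,\qquad|x|\le1 .$$
The pointwise limit $F=P_0+\lim_{\eta\to0}F_\eta$ exists and is semialgebraic. It is of class $\mathcal C^{m,\alpha}$ by the Arzelà–Ascoli theorem. Its graph over $B(0,1)$ lies in the closed set $Y$. $\square$

**Proof of Theorem 1.2.** Write $s=m+\alpha$, with $m\ge1$ and $0\le\alpha<1$. Make the same reductions, and let $P_a$ be the Taylor polynomial of $f$ of degree $<s$. Then (4.1) holds with $\omega(r)=Cr^\alpha$. The strategies of Corollary 6.2 already satisfy (6.3). The second deformation and Proposition 3.5 give a semialgebraic solution of class $\mathrm{Lip}^s$, which we can cut off outside a neighbourhood of $X$. $\square$

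**Final Remarks 6.3.** (1) It is essential that the conditions involve only the values of $f$. The equation $(1+x^2)f'(x)=1$ has no semialgebraic solution (cf. [BC]).

(2) Theorem 1.1 is also a regularity theorem. A system with a $\mathcal C^m$ solution has a solution that is $\mathcal C^{m,\alpha}$ for some $\alpha>0$, and analytic outside a nowhere dense semialgebraic set.

(3) The proof does not cover unbounded $X$, fibres that are not closed, or subanalytic data. It also gives no approximation of the derivatives of $f$, because the bound in Proposition 3.5 depends on the complexity of the strategy. Are the semialgebraic solutions dense in the $\mathcal C^m$ topology?
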